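\documentclass{scrartcl}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{assumption}[definition]{Assumption}
\newtheorem{examples}[definition]{Examples}
\newtheorem{problem}[definition]{Open Problem}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\newcommand{\later}{{\blacktriangleright}}
\newcommand{\Tr}{\mathsf{Tr}}
\newcommand{\sw}{\mathsf{sw}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

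\title{Keep Your Traces Small: Completeness in Bounded Dimension for Guarded and Unguarded Feedback}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Milius and Litak introduced guarded trace operators and called for completeness theorems and for a theory beyond the cartesian case. We describe the free guarded traced monoidal category and prove a completeness theorem that is new for ordinary traces too. If every generator has an output, an equation with at most $k$ feedback wires is derivable iff it holds in vector spaces of dimension at most $d(k)$, however large its two sides are. For a single loop, dimension $6$ suffices. We deduce that two elements of a free group are conjugate iff they have the same trace in every representation in $\SL_{12}(\CC)$. This answers a question of Lawton, Louder and McReynolds, and it shows that conjugacy classes of a free group are separated by finite quotients of polynomial size.
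\end{abstract}

\section{Introduction}

Recursion in a monoidal category takes the form of feedback: an output of a morphism is connected to one of its inputs. Joyal, Street and Verity~\cite{jsv} axiomatized this operation as a \emph{trace}. Two completeness theorems describe its equational laws:
\begin{itemize}
\item for cartesian products, a trace amounts to a Conway fixpoint operator~\cite{hasegawa}, and the laws of least fixpoints are those of iteration theories~\cite{be};
\item for general tensor products, an equation follows from the trace axioms iff it holds in finite-dimensional vector spaces of characteristic zero, by a theorem of Hasegawa, Hofmann and Plotkin~\cite{hhp}.
\end{itemize}

Milius and Litak~\cite{ml} defined \emph{guarded} traces, in which feedback passes through a ``later'' modality $\later$. They worked with cartesian categories, and named completeness, classifying theories and the monoidal case as goals for further research. Goncharov and Schr\"oder~\cite{gs} studied a related monoidal notion in which guardedness is a predicate on morphisms.

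In the monoidal case a basic question is open even without guards: \emph{how large must a model be in order to refute a false equation?} The spaces used in~\cite{hhp}, and in Selinger's analogous theorem for Hilbert spaces~\cite{selinger12}, grow with the equation. Dimension $2$ is too small, since Par\'e's identity
\begin{equation}\label{eq:pare}
\tr(AABBAB)=\tr(AABABB)
\end{equation}
holds for all $2\times2$ matrices. Whether any fixed dimension suffices was left open~\cite{selinger12}.

Equations of the shape~\eqref{eq:pare} have their own history in group theory. Horowitz~\cite{horowitz} found arbitrarily large families of pairwise non-conjugate elements of a free group with identical traces on $\SL_2(\CC)$. Anderson~\cite{anderson} considered what happens in higher dimension. Lawton, Louder and McReynolds~\cite{llm} asked whether traces in some fixed dimension separate all conjugacy classes of a free group, and related this to the size of separating finite quotients. We know of no earlier bound on the dimension, either for words or for group elements.

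In Section~\ref{sec:diag} we show that two guarded terms are provably equal iff they have the same string diagram after all guards are erased (Theorem~\ref{thm:coh}). The task is then to recover a diagram from its values in small dimension. Our tool, presented in Section~\ref{sec:mom}, comes from crystallography: a rational-valued function on a finite cyclic group is determined up to translation by its autocorrelations of order at most six~\cite{gm}. The main observation of this paper is that traces in bounded dimension compute such autocorrelations.

Section~\ref{sec:loops} applies this to single loops. Traces of $6\times6$ matrices determine a word up to rotation (Theorem~\ref{thm:words}). Traces in $\SL_{12}(\CC)$ determine an element of a free group up to conjugacy (Theorem~\ref{thm:group}).

Section~\ref{sec:main} treats arbitrary equations, guarded or not. The dimension needed depends only on the number of feedback wires and of occurrences of generators without outputs (Theorem~\ref{thm:main}). It does not depend on the signature or on the size of the terms. We obtain a compactness theorem and a decision procedure for recursively defined families of diagrams (Corollary~\ref{cor:hilbert}).

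We do not remove the dependence on the number of feedback wires, so the question in~\cite{selinger12} remains open in full generality. Section~\ref{sec:conc} lists this and other open problems. The proof of Theorem~\ref{thm:coh} is in the appendix.

\subsection{Notational Conventions}

We write $g\cdot f$ for composition and let objects stand for their identities. Monoidal categories and functors are treated as strict, and $\sw_{A,B}:A\otimes B\to B\otimes A$ is the symmetry. The categorical trace is $\Tr$ and the trace of a matrix is $\tr$. Given matrices $M_a$ and a word $w=a_1\cdots a_\ell$, we put $M_w=M_{a_1}\cdots M_{a_\ell}$.

\section{Guarded Traces and Their Diagrams}\label{sec:diag}

This section fixes the axioms and reduces provability to isomorphism of diagrams.

\subsection{Definition and Examples of Guarded Traces}

\begin{assumption}\label{ass}
Throughout, $(\C,\otimes,I)$ is a symmetric monoidal category, $\later$ is a strict symmetric monoidal endofunctor, and $p:\mathsf{Id}\to\later$ is a monoidal natural transformation with $\later p=p\later$.
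\end{assumption}

\begin{definition}\label{def:tr}
A \emph{guarded trace operator} is a family of maps
\[
\Tr^X:\C(\later X\otimes A,X\otimes B)\to\C(A,B)
\]
that satisfies all well-typed instances of the following equations.
\[
\begin{array}{ll}
\textbf{Tightening (T)} & \Tr^X((X\otimes v)\cdot f\cdot(\later X\otimes u))=v\cdot\Tr^X(f)\cdot u\\[2pt]
\textbf{Sliding (Sl)} & \Tr^X((h\otimes B)\cdot f)=\Tr^{X'}(f\cdot(\later h\otimes A))\quad\text{for }h:X'\to X\\[2pt]
\textbf{Vanishing (V)} & \Tr^I(f)=f,\qquad \Tr^{X\otimes Y}(f)=\Tr^Y(\Tr^X(f))\\[2pt]
\textbf{Superposing (S)} & \Tr^X(f\otimes C)=\Tr^X(f)\otimes C\\[2pt]
\textbf{Yanking (Y)} & \Tr^X(\sw_{\later X,X})=p_X\\[2pt]
\textbf{Later (L)} & \later\Tr^X(f)=\Tr^{\later X}(\later f)
\end{array}
\]
\end{definition}

\begin{remark}
The first five axioms are those of~\cite[Section~4]{ml}. The setting there is wider, as $\later$ need only be comonoidal and pointed. Assumption~\ref{ass} and axiom (L) say that $\later$ respects all the structure.
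\end{remark}

\begin{examples}\label{ex}
\begin{enumerate}[(1)]
\item If $\later$ and $p$ are identities, we get the traced symmetric monoidal categories of~\cite{jsv}. Finite-dimensional vector spaces with the tensor product and partial trace form one.
\item Let $\C$ be a unique guarded fixpoint category~\cite{ml} in which $\later$ preserves finite products and $\later p=p\later$. Examples are the topos of trees~\cite{bmss} and complete $1$-bounded metric spaces. The first five axioms hold by~\cite[Sections~3 and~4]{ml}. Moreover $\later(f^\dagger)$ solves the fixpoint equation of $\later f$, so it equals $(\later f)^\dagger$, and (L) follows.
\end{enumerate}
\end{examples}

\subsection{Terms and Diagrams}

A \emph{signature} has finitely many sorts and finitely many generators $f:A\to B$. Here $A$ and $B$ are lists of expressions $\later^nX$, with $X$ a sort. Their entries are the \emph{inputs} and \emph{outputs} of $f$. \emph{Guarded terms} are built from generators, identities, symmetries and $p$ by means of $\cdot$, $\otimes$, $\later$ and $\Tr$. \emph{Plain} signatures and terms are defined likewise, without $\later$ and $p$ and with the ordinary trace. The \emph{erasure} of a guarded term is the plain term obtained by deleting every $\later$ and replacing every $p$ by an identity.

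\begin{definition}
A \emph{diagram} over a plain signature consists of
\begin{itemize}
\item a finite set of \emph{boxes}, each labelled by a generator and having one \emph{port} for each input and each output of that generator;
\item a sort-preserving bijection from output ports to input ports, whose pairs are the \emph{wires};
\item for each sort, a number of \emph{bare loops}.
\end{itemize}
An isomorphism is a bijection of boxes that preserves labels and wires, port by port, between diagrams with the same numbers of bare loops.
\end{definition}

A plain term $t:A\to B$ has a diagram with one box for each occurrence of a generator. As in~\cite{hhp,selinger12}, we attach its external wires to one further box, labelled by a new generator $\star:B\to A$. The diagram of a guarded term is that of its erasure. A \emph{cycle} always means a directed cycle of wires that avoids $\star$. A diagram is \emph{acyclic} if it has no cycles and no bare loops.

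We use two standard facts; see~\cite{js,jsv,hhp} and the survey~\cite{selinger11}.
\begin{enumerate}[(F1)]
\item Plain terms without $\Tr$, modulo the axioms of symmetric monoidal categories, correspond bijectively to isomorphism classes of acyclic diagrams with one box $\star$.
\item Two plain terms of the same type are equal by the axioms of traced symmetric monoidal categories iff their diagrams are isomorphic.
\end{enumerate}
The guarded counterpart of (F2), proved in Appendix~\ref{app}, describes the free guarded traced category on a signature.

\begin{theorem}\label{thm:coh}
The diagram of a guarded term has no bare loops. Two guarded terms of the same type are equal by Assumption~\ref{ass} and the axioms of Definition~\ref{def:tr} iff their diagrams are isomorphic.
\end{theorem}

An \emph{interpretation} assigns a space $\QQ^{d_X}$ with $d_X\ge1$ to each sort $X$ and a linear map to each generator. We view this map as an array with one index per port. A \emph{state} of a diagram assigns an index in $\{1,\dots,d_X\}$ to each wire of sort $X$. The \emph{value} of a diagram with $b_X$ bare loops of sort $X$ is
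\[
\prod_X d_X^{\,b_X}\ \sum_{\text{states}}\ \prod_{\text{boxes }v}(\text{the entry of the array of $v$ selected by the state}).
\]
The value of the diagram of a term $t$ is $\tr(\star\cdot t)$. Thus, if two terms denote the same linear map, their diagrams have the same value however $\star$ is interpreted. In the absence of bare loops, enlarging the spaces and padding all arrays with zeros does not change values.

\section{Reconstruction from Moments}\label{sec:mom}

Let a finite group $\Gamma$ act on a finite set $Y$. The \emph{$\Gamma$-moments of order $r$} of a function $f:Y\to\QQ$ are the numbers
\[
m_f(y_1,\dots,y_r)=\sum_{\gamma\in\Gamma}f(\gamma y_1)\cdots f(\gamma y_r)\qquad(y_1,\dots,y_r\in Y).
\]
They are the same for $f$ and for each translate $f^\gamma:y\mapsto f(\gamma y)$. We need a converse.

\begin{proposition}\label{prop:mom}
Let $A$ be an abelian subgroup of index $J$ in $\Gamma$, generated by $c\ge1$ elements. Let $f,f':Y\to\QQ$. Then $f'$ is a translate of $f$ in each of the following cases:
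\begin{enumerate}[(1)]
\item $\Gamma=A$, and the moments of $f$ and $f'$ agree up to order $3c+3$;
\item the $\Gamma$-moments of $f$ and $f'$ agree up to order $2J(3c+3)$.
\end{enumerate}
\end{proposition}

For a cyclic group acting on itself, part (1) is due to Gr\"unbaum and Moore~\cite{gm}. Finite abelian groups were treated by Pebody~\cite{pebody}. We claim no novelty for (1), but include a proof along the same Fourier-analytic lines, since we need arbitrary actions.

\begin{lemma}\label{lem:char}
Let $(B,+)$ be a finite abelian group generated by $c\ge1$ elements. Let $K\subseteq B$ contain, with each element $k$, all generators of $\langle k\rangle$. Let $\omega:K\to\CC^\times$ satisfy
\[
\omega(k_1)\cdots\omega(k_r)=1\quad\text{whenever }k_1+\dots+k_r=0\text{ and }r\le3c+3.
\]
Then $\omega$ extends to a homomorphism $B\to\CC^\times$.
\end{lemma}

\begin{proof}
We have $-K=K$ and $\omega(-k)=\omega(k)^{-1}$. Hence two equal sums of elements of $K$, with at most $3c+3$ terms in total, give equal products under $\omega$.

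\emph{Cyclic subgroups.} Let $k\in K$ and let $H=\langle k\rangle$ have order $n$. Every $x\in2H$ is a sum $a+b$ of two generators of $H$. By the Chinese remainder theorem it suffices to check this modulo prime powers. For an odd prime choose $a\not\equiv0,x$ modulo that prime. For the prime $2$ choose $a=1$.

Put $\psi(x)=\omega(a)\omega(b)$. Relations with four terms show that $\psi$ is well defined on $2H$. Relations with six terms show that it is a homomorphism. Since $\psi(2k)=\omega(k)^2$, we get $\psi(2jk)=\omega(k)^{2j}$ for all integers $j$.

We claim that $\omega(k)^n=1$. If $n$ is even, then $\omega(k)^n=\psi(0)=1$. If $n$ is odd, then $k\in2H$, and a relation with three terms gives $\omega(k)=\psi(k)=\psi((n+1)k)=\omega(k)^{n+1}$.

Every generator of $H$ has the form $uk$ with $u$ an odd integer. A relation with four terms gives $\omega(uk)=\omega(k)\psi((u-1)k)=\omega(k)^u$. Therefore $\omega_H(jk)=\omega(k)^j$ is a character of $H$ that agrees with $\omega$ on all generators of $H$.

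Every element of $H$ lies in $2H$ or in $k+2H$, so it is a sum of at most three generators. Let $\mathcal H=\{\langle k\rangle:k\in K\}$. For $H_i\in\mathcal H$, $h_i\in H_i$ and $s\le c+1$ we obtain
\begin{equation}\label{eq:rel}
h_1+\dots+h_s=0\quad\Longrightarrow\quad\omega_{H_1}(h_1)\cdots\omega_{H_s}(h_s)=1.
\end{equation}

\emph{Gluing.} Fix a prime $q$ and let $P$ be the $q$-primary part of $\langle K\rangle$. It is the sum of the $q$-primary parts $H^{(q)}$ of the groups $H\in\mathcal H$. As a subgroup of $B$ it is generated by $c$ elements, so $P/qP$ has dimension at most $c$. A set that spans $P/qP$ generates $P$. Hence $P=H_1^{(q)}+\dots+H_s^{(q)}$ for some $H_1,\dots,H_s\in\mathcal H$ with $s\le c$.

For $h_i\in H_i^{(q)}$, send $h_1+\dots+h_s$ to $\prod_i\omega_{H_i}(h_i)$. By~\eqref{eq:rel}, this is a well-defined character of $P$, and it agrees with $\omega_H$ on $H^{(q)}$ for every $H\in\mathcal H$. Combining these characters over all primes gives a character of $\langle K\rangle$ that extends $\omega$. It extends to $B$ because $\CC^\times$ is divisible.
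\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mom}]
(1) For a character $\chi$ of $A$ put $\widehat f(\chi,y)=\sum_{a\in A}\chi(a)f(ay)$. If $\chi_1\cdots\chi_r=1$, then
\begin{equation}\label{eq:fourier}
\prod_{i=1}^r\widehat f(\chi_i,y_i)=\frac1{|A|}\sum_{a_1,\dots,a_r\in A}\chi_1(a_1)\cdots\chi_r(a_r)\,m_f(a_1y_1,\dots,a_ry_r).
\end{equation}
For $r\le3c+3$ this product is therefore the same for $f$ and $f'$.

Let $K$ be the set of $\chi$ for which $\widehat f(\chi,-)$ is not identically zero. The case $r=2$ shows that $\widehat f(\chi,y)\overline{\widehat f(\chi,y')}$ is unchanged when $f$ is replaced by $f'$. Consequently $\widehat{f'}(\chi,-)$ vanishes for $\chi\notin K$, and it equals $\omega(\chi)\widehat f(\chi,-)$ for a nonzero scalar $\omega(\chi)$ if $\chi\in K$.

Suppose that $u$ is coprime to the order of $\chi$. Since $f$ is rational-valued, $\widehat f(\chi^u,y)$ is a Galois conjugate of $\widehat f(\chi,y)$. So $\chi\in K$ implies $\chi^u\in K$. Choosing the $y_i$ in~\eqref{eq:fourier} so that all factors are nonzero, we see that $\omega$ satisfies the hypothesis of Lemma~\ref{lem:char} in the character group of $A$, which is isomorphic to $A$.

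Thus there is $a_0\in A$ with $\omega(\chi)=\chi(a_0)^{-1}$ for all $\chi\in K$. The functions $f'$ and $f^{a_0}$ now have the same transform, so they are equal.

(2) Suppose that $f$ is not a translate of $f'$. The translates of $f'$ form at most $J$ orbits $O_j$ under $A$. By (1), for each $j$ there is an $A$-moment $\mu_j$ of order at most $3c+3$ whose constant value $b_j$ on $O_j$ differs from $\mu_j(f)$. Put
\[
Q(g)=\prod_j(\mu_j(g)-b_j)^2\qquad(g:Y\to\QQ).
\]
This is a polynomial of degree at most $2J(3c+3)$ in the values of $g$. Hence $\sum_\gamma Q(g^\gamma)$ is a fixed linear combination of $\Gamma$-moments of $g$ of at most that order. But this sum is zero for $g=f'$ and positive for $g=f$, a contradiction.
\end{proof}

\section{Single Loops}\label{sec:loops}

The simplest use of feedback closes a sequence of endomorphisms into a loop. We treat this case first, because it displays the method and gives small constants.

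\subsection{Words}

\begin{theorem}\label{thm:words}
Let $u$ and $v$ be words over a finite alphabet. If $\tr M_u=\tr M_v$ for every choice of rational $6\times6$ matrices $M_a$, then $v$ is a cyclic rotation of $u$.
\end{theorem}

\begin{proof}
Zero matrices distinguish the empty word from all others, so assume that both words are nonempty. By padding with zeros, the hypothesis holds in all dimensions up to $6$. Being a polynomial identity, it also holds for matrices whose entries are polynomials.

Identify the letters with distinct positive integers. For $w=a_1\cdots a_\ell$ put $N=a_1+\dots+a_\ell$ and
\[
S_w=\{a_1+\dots+a_j:0\le j<\ell\}\subseteq\ZZ/N.
\]
The gaps between successive points of $S_w$ spell $w$. It therefore suffices to show that $S_v$ is a translate of $S_u$. The $1\times1$ matrices $M_a=ez^a$ give $\tr M_w=e^\ell z^N$, so $u$ and $v$ have the same $\ell$ and the same $N$.

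Let $2\le r\le6$, and index rows and columns by $\ZZ/r$. Let $Z$ be the diagonal matrix with entries $z_1,\dots,z_r$. Let $E$ have ones on the diagonal, the entry $e_i$ in position $(i-1,i)$ for each $i$, and zeros elsewhere. Put $M_a=EZ^a$. Then
\[
\tr M_w=\sum_{\kappa:\ZZ/\ell\to\ZZ/r}\ \prod_{j=1}^{\ell}E_{\kappa(j-1),\kappa(j)}\,z_{\kappa(j)}^{a_j}.
\]
Regard $\kappa$ as a colouring of the gaps of $S_w$. A term contains each $e_i$ exactly once iff the colour changes exactly $r$ times, once from $i-1$ to $i$ for each $i$. Such a colouring is given by distinct points $s_1,\dots,s_r\in S_w$ in cyclic order. The exponent of $z_i$ is then the distance from $s_i$ forward to $s_{i+1}$.

So, for positive $g_1,\dots,g_r$ with sum $N$, the coefficient of $e_1\cdots e_rz_1^{g_1}\cdots z_r^{g_r}$ is
\[
\#\{s\in\ZZ/N:\ s,\ s+g_1,\ \dots,\ s+g_1+\dots+g_{r-1}\in S_w\}.
\]
Let $\ZZ/N$ act on itself. In a moment of the indicator function of $S_w$, repeated arguments may be dropped. Hence every moment of order between $1$ and $6$ equals either $\ell$ or one of these coefficients. Proposition~\ref{prop:mom}(1), with $c=1$, finishes the proof.
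\end{proof}

\subsection{Words with Inverses}

If the generators are invertible, a letter and its inverse cannot be interpreted independently. They do become independent in a leading coefficient, at the price of doubling the dimension. The construction is a block version of the usual ping-pong argument with attracting and repelling directions.

\begin{theorem}\label{thm:group}
Let $F$ be a free group of finite rank and let $u,v\in F$. If $\tr\rho(u)=\tr\rho(v)$ for every homomorphism $\rho:F\to\SL_{12}(\CC)$, then $u$ and $v$ are conjugate in $F$.
\end{theorem}

\begin{proof}
Let $\Sigma$ consist of the free generators and their inverses, and write $\bar a$ for the inverse of $a\in\Sigma$. We may assume that $u$ and $v$ are cyclically reduced words over $\Sigma$.

Choose pairwise linearly independent columns $x_a\in\CC^2$ for $a\in\Sigma$. Let $\xi_a$ be the row with $\xi_ax_a=1$ and $\xi_ax_{\bar a}=0$, and put $P_a=x_a\xi_a$. Then $P_a$ and $P_{\bar a}$ are complementary projections of rank one. For a nonempty cyclically reduced word $w=a_1\cdots a_\ell$ we have
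\[
\tr P_w=\prod_{j\in\ZZ/\ell}\xi_{a_j}x_{a_{j+1}}\ne0,
\]
because $a_{j+1}\ne\bar a_j$. For the empty word, $\tr P_w=2$.

Now take $t\in\CC^\times$ and matrices $M_a\in\SL_6(\CC)$ for all $a\in\Sigma$, with no relation between $M_a$ and $M_{\bar a}$. Define
\[
\rho(a)=t\,P_a\otimes M_a+t^{-1}P_{\bar a}\otimes M_{\bar a}^{-1}.
\]
Then $\rho(a)\rho(\bar a)=(P_a+P_{\bar a})\otimes1=1$ and $\det\rho(a)=t^6t^{-6}=1$. So $\rho$ defines a homomorphism $F\to\SL_{12}(\CC)$. For $w$ of length $\ell$, the trace $\tr\rho(w)$ is a Laurent polynomial in $t$ of degree at most $\ell$. Its coefficient at $t^\ell$ is $\tr P_w\cdot\tr M_w$.

Taking all $M_a=1$ shows that $u$ and $v$ have the same length and that $\tr P_u=\tr P_v\ne0$. It follows that
\begin{equation}\label{eq:sl6}
\tr M_u=\tr M_v\qquad\text{for all choices of }M_a\in\SL_6(\CC).
\end{equation}
Let one $M_a$ be diagonal with entries $\mu,\mu^{-1},1,1,1,1$, and let all the others be $1$. Then $\tr M_w=\mu^n+\mu^{-n}+4$, where $n$ counts the occurrences of $a$ in $w$. Thus each letter occurs equally often in $u$ and in $v$.

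The two sides of~\eqref{eq:sl6} are therefore homogeneous of the same degree in each $M_a$. So the identity extends to $\GL_6(\CC)$ by scaling, and to all $6\times6$ matrices by density. By Theorem~\ref{thm:words}, $v$ is a rotation of $u$.
\end{proof}

The passage from separating traces to small finite quotients in the next corollary follows~\cite{llm}.

\begin{corollary}\label{cor:group}
Let $F$ be a free group of finite rank $m$.
\begin{enumerate}[(1)]
\item There is a single homomorphism $F\to\SL_{12}(\CC)$ under which non-conjugate elements always have different traces.
\item Any two non-conjugate elements of length at most $n$ have non-conjugate images in a finite group of order $O((n\log n)^{144})$. The implied constant depends only on $m$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By Theorem~\ref{thm:group}, each non-conjugate pair has equal traces only on a proper closed subvariety of the irreducible variety $\SL_{12}(\CC)^m$. Countably many such subvarieties do not cover it.

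(2) Send the free generators to generic $12\times12$ matrices, and let $\Delta$ be the product of their determinants. Then $Q=\Delta^n(\tr\rho(u)-\tr\rho(v))$ is a nonzero integer polynomial of degree $O(n)$. Hence $\Delta Q$ is nonzero at some integer point with entries of size $O(n)$. Its value there has size $n^{O(n)}$. By Chebyshev's estimate, some prime $q=O(n\log n)$ does not divide this value. Reduction modulo $q$ gives a homomorphism $F\to\GL_{12}(\ZZ/q)$ under which $u$ and $v$ have different traces.
\end{proof}

\section{Completeness in Bounded Dimension}\label{sec:main}

We now turn to arbitrary terms. We shall redraw a diagram as a few circles joined by chords, and then read off the moments of the chords much as in Theorem~\ref{thm:words}.

\begin{definition}
An occurrence of $\Tr^X$ in a term has one \emph{feedback wire} for each entry of the list $X$. The \emph{feedback number} of a term is its total number of feedback wires plus the number of occurrences in it of generators without outputs.
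\end{definition}

\begin{theorem}\label{thm:main}
For $k\ge0$ put
\[
c_k=2k+1,\qquad R=2\,(c_k)!\,(3c_k+3)+c_k,\qquad d(k)=8R^2(R+1).
\]
Let $s$ and $t$ be terms of the same type, over any signature, each of feedback number at most $k$.
\begin{enumerate}[(1)]
\item If $s$ and $t$ are plain, then $s=t$ holds in all traced symmetric monoidal categories iff it holds under all interpretations of the sorts by rational vector spaces of dimension at most $d(k)$.
\item If $s$ and $t$ are guarded, then $s=t$ holds in all categories with a guarded trace operator iff its erasure holds under all interpretations that send every sort to $\QQ^{d(k)}$.
\end{enumerate}
\end{theorem}

In particular, the single dimension $d(0)$ is complete for symmetric monoidal categories over all signatures in which every generator has an output.

\subsection{Contours}

Call a wire \emph{principal} if it starts at the first output port of a box other than $\star$. Let $\Omega$ be the set of ports of a diagram. The \emph{label} $\lambda(x)$ of a port $x$ records the generator of its box and which input or output of that generator it is. Let $\Lambda$ be the finite set of all labels.

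We define two permutations of $\Omega$. The first, $\sigma$, moves cyclically through the ports of each box, through the inputs in order and then the outputs in order. The second, $\iota$, exchanges the two ends of each principal wire and fixes all other ports.

\begin{definition}
The \emph{contours} of the diagram are the orbits of $\varphi=\sigma\cdot\iota$.
\end{definition}

These are the boundary components of the ribbon graph formed by the boxes and the principal wires.

\begin{lemma}\label{lem:contours}
The diagram of a term of feedback number at most $k$ has at most $2k+1$ contours.
\end{lemma}

\begin{proof}
Consider the graph whose vertices are the boxes with at least one port and whose edges are the principal wires. At most one edge leaves each box. So each component is either a tree containing exactly one box that no edge leaves, or a tree with one more edge, which closes a cycle.

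A component of the first kind contains $\star$ or a generator without outputs. The cycle in a component of the second kind passes through a feedback wire of the term, and disjoint cycles use different feedback wires. Hence there are at most $k$ components besides that of $\star$, which is of the first kind.

Now start with $\sigma$, which has one orbit per box, and multiply by the commuting transpositions that make up $\iota$. Take the tree edges first. Each of them merges two orbits, so a spanning tree leaves one orbit per component. The extra edge, if there is one, splits this orbit in two.
\end{proof}

The next lemma says that an interpretation can carry information along contours. A \emph{tagging} $\tau$ assigns to each wire a number in $\{0,\dots,r\}$. We write $\tau(x)$ for the tag of the wire at the port $x$.

\begin{lemma}\label{lem:local}
Let $M$ be a nonempty finite set of colours, let $r\ge0$, and let
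\[
W:\Lambda\times\{0,\dots,r\}\times M\times M\to\QQ.
\]
There is an interpretation, with all sorts of dimension $2(r+1)|M|^2$, under which every diagram without bare loops has the value
\begin{equation}\label{eq:local}
\sum_{\tau}\ \sum_{\kappa:\Omega\to M}\ \prod_{x\in\Omega}W\bigl(\lambda(x),\tau(x),\kappa(\varphi^{-1}x),\kappa(x)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let the index on a wire consist of a bit, a tag, and a colour for each of its two ends. The bit is meant to say whether the wire is principal. We set an entry of the array of a box to zero unless this bit is correct at all output ports of the box. The remaining states correspond bijectively to pairs $(\tau,\kappa)$.

Let $x$ be a port of a box, and let $y=\sigma^{-1}x$, a port of the same box. Then $\varphi^{-1}x=\iota y$ is either $y$ or the other end of the wire at $y$, according to the bit on that wire. So the factor of~\eqref{eq:local} for $x$ is determined by the indices at the box. Define the remaining entries of its array as the product of these factors over its ports.
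\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Soundness follows from Example~\ref{ex}(1). For the converse, let $G$ and $G'$ be the diagrams of $s$ and $t$. They have equal values under all interpretations of dimension at most $d(k)$. In case (2) this follows by padding, since there are no bare loops. By (F2) and Theorem~\ref{thm:coh}, it suffices to prove that $G$ and $G'$ are isomorphic.

\medskip\noindent\emph{Step 1: bare loops and boxes without ports.}
Interpret every sort in dimension $1$ and every generator by an arbitrary scalar. This shows that each generator labels equally many boxes in $G$ and in $G'$.

In case (1), also give one sort $X$ dimension $2$ and the others dimension $1$. Let every array have the entry $1$ where all indices are $1$, and zeros elsewhere. The value is $2^{b_X}$, so the numbers of bare loops agree.

We may therefore remove all bare loops and all boxes without ports from both diagrams. If no ports remain, we are done. Otherwise the sums~\eqref{eq:local} agree for $G$ and $G'$ whenever $2(r+1)|M|^2\le d(k)$. Since this holds for all rational weights, it holds for polynomial weights too.

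\medskip\noindent\emph{Step 2: lengths of contours.}
Take $r=0$ and $M=\{0,1\}$. Let $W(a,0,m,m')$ be $z^{m}$ if $m=m'$, and $0$ otherwise. Then~\eqref{eq:local} equals $\prod_j(1+z^{N_j})$, where $N_1,\dots,N_c$ are the lengths of the contours. This polynomial determines the multiset of lengths: its least positive exponent is the least $N_j$, and we can divide by that factor and repeat.

We may thus identify the ports of both diagrams with
\[
\Omega=\ZZ/N_1\sqcup\dots\sqcup\ZZ/N_c,
\]
in such a way that $\varphi$ adds $1$ in each summand. By Lemma~\ref{lem:contours}, $1\le c\le c_k$.

Let $\Gamma$ be the group of permutations of $\Omega$ that commute with $\varphi$. Those that preserve each contour form the abelian subgroup $A=\prod_j\ZZ/N_j$. It is generated by $c$ elements and has index at most $c!$.

\medskip\noindent\emph{Step 3: diagrams as functions.}
Let $\Gamma$ act on $Y=\Omega\times\Omega\times\Lambda\times\Lambda$ through the first two coordinates. Put $f(x,x',a,a')=1$ if $G$ has a wire from $x$ to $x'$ and these ports have the labels $a$ and $a'$. Let $f$ be $0$ otherwise. Define $f'$ from $G'$ in the same way.

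Suppose that $f'=f^\gamma$. Then $\gamma$ maps the ports of $G'$ to those of $G$, preserving wires and labels. It therefore preserves $\iota$. It also preserves $\varphi$, and hence $\sigma=\varphi\cdot\iota$, whose orbits are the boxes. So $\gamma$ is an isomorphism. By Proposition~\ref{prop:mom}(2), it remains to show that $f$ and $f'$ have the same moments up to order $2\,c!\,(3c+3)$.

\medskip\noindent\emph{Step 4: reduction to special moments.}
The \emph{ends} of $y=(x,x',a,a')$ are $x$ and $x'$. Every port lies on exactly one wire. Hence, for each $x\in\Omega$,
\[
m_f(y_1,\dots,y_r)=\sum_{y\text{ with an end }x}m_f(y_1,\dots,y_r,y),
\]
and likewise for $f'$. After at most $c$ uses of this identity, we may assume that the ends of the $y_i$ meet every contour, and that $r\le R$.

Since $f$ and $f'$ take only the values $0$ and $1$, repeated arguments may be dropped. If two of the ends then coincide, both moments vanish. So it suffices to treat arguments $y_i=(x_i,x_i',a_i,a_i')$, for $1\le i\le r\le R$, whose $2r$ ends are distinct and meet every contour.

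\medskip\noindent\emph{Step 5: computing these moments.}
Let $M=\{1,\dots,r\}\times\{\mathrm{out},\mathrm{in}\}$, and call its elements \emph{marks}. The \emph{reference placement} puts $(i,\mathrm{out})$ at $x_i$ and $(i,\mathrm{in})$ at $x_i'$. The \emph{required labels} of these marks are $a_i$ and $a_i'$, respectively. For $\mu\in M$, let $\pi(\mu)$ be the next mark along $\varphi$ in the reference placement, and let $n_\mu\ge1$ be the distance to it. Since every contour carries a mark, the permutation $\pi$ has exactly $c$ orbits.

We use $M$ as the set of colours, and take indeterminates $e_\mu$ and $z_\mu$ for $\mu\in M$. Define $W$ as follows, with all unlisted values zero.
\begin{itemize}
\item $W(a,0,m,m)=z_m$ for every label $a$ and every colour $m$.
\item Let $i\ge1$. Let $\mu$ be $(i,\mathrm{out})$ if $a$ labels an output, and $(i,\mathrm{in})$ if $a$ labels an input. Then $W(a,i,\pi^{-1}(\mu),\mu)=e_\mu z_\mu$, provided that $a$ is the required label of $\mu$.
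\end{itemize}
We claim that, for $G$, the coefficient of $\prod_\mu e_\mu z_\mu^{n_\mu}$ in~\eqref{eq:local} is $m_f(y_1,\dots,y_r)$.

Consider a nonzero term that contains each $e_\mu$ exactly once. Each tag $i\ge1$ then lies on exactly one wire. Place the marks $(i,\mathrm{out})$ and $(i,\mathrm{in})$ at the source and target of that wire. These ports have the required labels.

On a contour that carries a mark, the definition of $W$ forces the colouring: each port has as its colour the last mark at or before it. It also forces the mark following $\mu$ to be $\pi(\mu)$. So the marks on this contour form exactly one orbit of $\pi$. There are $c$ orbits and $c$ contours, hence every contour carries a mark. The whole colouring is therefore determined by the tagging, and the exponent of $z_\mu$ is the distance from $\mu$ to $\pi(\mu)$.

These distances all equal the $n_\mu$ iff the placement is the image of the reference placement under some $\gamma\in\Gamma$. Such a $\gamma$ is unique, because the marks meet every contour. The conditions on wires and labels say exactly that $f(\gamma y_i)=1$ for all $i$. Conversely, each $\gamma$ with this property gives one such term, with coefficient $1$. This proves the claim.

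The same $W$ computes $m_{f'}(y_1,\dots,y_r)$ from $G'$. The dimension used is $2(r+1)(2r)^2\le d(k)$, so the two moments agree. \qed

\subsection{Recursively Defined Diagrams}

A dimension that is independent of size lets us treat infinitely many equations at once. We use the method of Guba~\cite{guba} for word equations (see also Albert and Lawrence~\cite{al}), in the algorithmic form used by Seidl, Maneth and Kemper~\cite{smk}.

Fix a plain signature in which every generator has an output, and add finitely many typed \emph{unknowns}. A \emph{substitution} replaces each unknown by a term of the same type without $\Tr$. It is \emph{closed} if these terms contain no unknowns. A closed substitution $\theta$ \emph{solves} $s=t$ if $s\theta=t\theta$ follows from the trace axioms.

\begin{corollary}\label{cor:hilbert}
\begin{enumerate}[(1)]
\item Every set of equations in the unknowns, with a common bound on the number of feedback wires, has a finite subset with the same solutions.
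\item Given an equation $s=t$, substitutions $\theta_1,\dots,\theta_e$ and a closed substitution $\theta_0$, it is decidable whether every composite $\theta_{i_1}\cdots\theta_{i_n}\theta_0$, with $n\ge0$ and $1\le i_j\le e$, solves $s=t$.
\end{enumerate}
\end{corollary}

\begin{proof}
All closed instances of the equations have feedback number at most some $k$. There are finitely many ways to assign dimensions at most $d(k)$ to the sorts. For each of them, form the polynomial ring over $\QQ$ in the array entries of the generators and the unknowns. An equation gives finitely many polynomials, namely the entries of the difference of its sides. A substitution gives a ring endomorphism. By Theorem~\ref{thm:main}, $\theta$ is a solution iff it sends these polynomials to zero for every choice of dimensions.

Part (1) now follows from Hilbert's basis theorem.

For (2), fix the dimensions. Let $I_0$ be the ideal generated by the polynomials of $s=t$, and let $I_{n+1}$ be generated by $I_n$ and its images under $\theta_1,\dots,\theta_e$. This chain stabilizes, and it does so as soon as $I_{n+1}=I_n$, which Gr\"obner bases detect. It remains to test whether $\theta_0$ annihilates the generators of $I_n$.
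\end{proof}

\section{Conclusions and Future Work}\label{sec:conc}

We have identified the free guarded traced monoidal category and shown that its equations, like those of ordinary traces, can be tested in a dimension bounded in terms of the feedback number alone. For single loops this settles whether a fixed dimension suffices. Nontrivial identities like those of Par\'e and Horowitz cease to exist by dimensions $6$ and $12$, respectively.

\begin{problem}
Can $d(k)$ in Theorem~\ref{thm:main} be chosen independently of $k$?
\end{problem}

By our theorem, a negative answer would require equations of unbounded feedback number.

\begin{problem}
What are the least dimensions for which Theorems~\ref{thm:words} and~\ref{thm:group} hold? Both are at least $3$.
\end{problem}

Finally, Theorem~\ref{thm:coh} relies on Assumption~\ref{ass} and on (L). For the general comonoidal modalities proposed in~\cite{ml}, the guards can no longer simply be erased, and a different description of the free category will be needed.

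\appendix

\section{Proof of Theorem~\ref{thm:coh}}\label{app}

Erasure turns each guarded axiom into a law of traced symmetric monoidal categories. So provably equal guarded terms have isomorphic diagrams, by (F2). For the converse we show that all ways of restoring the guards in a diagram are related by Sliding. The argument is an instance of the retiming of circuits~\cite{ls}.

\paragraph{Timings.}
Fix a guarded type $A\to B$ and a diagram of the erased type without bare loops. Assign to each box $v$ a level $\ell(v)\ge0$, with $\ell(\star)=0$, and read a box labelled $f$ as $\later^{\ell(v)}f$. Each wire then runs from a port of some type $\later^iX$ to a port of some type $\later^jX$. Its \emph{slack} is $j-i$.

We call $\ell$ a \emph{timing} if all slacks are nonnegative and every cycle has positive total slack. The total slack of a cycle does not depend on $\ell$. Given a timing, insert on each wire the $j-i$ boxes $p_{\later^iX},\dots,p_{\later^{j-1}X}$, which we call \emph{delays}.

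\paragraph{The term of a timing.}
A \emph{cut} is a set of delays that meets every cycle. Delete the delays of a cut, and treat their loose ends as external wires. This leaves an acyclic diagram of some type $\later Z\otimes A\to Z\otimes B$. By (F1) it determines a term $g$ up to provable equality, and we form $\Tr^Z(g)$. By (Sl), applied to symmetries, the order in which the cut is listed does not matter.

We claim that the choice of cut does not matter either. Suppose that $g$ still contains a delay $p_X$. Since $g$ is acyclic, we can write $g=v\cdot(p_X\otimes C)\cdot u$. Deleting this delay gives
\[
g'=(X\otimes v)\cdot(\sw_{\later X,X}\otimes C)\cdot(\later X\otimes u).
\]
By (T), (S) and (Y) we have $\Tr^X(g')=g$, so (V) gives $\Tr^{X\otimes Z}(g')=\Tr^Z(g)$. Thus every cut gives the same result as the cut consisting of all delays. We denote this result by $[\ell]$.

\paragraph{Every term comes from a timing.}
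Every guarded term $t$ is provably equal to a term $\Tr^Z(g)$, where $g$ is built from morphisms $\later^nf$ and $p_{\later^nX}$ by the symmetric monoidal operations. This follows by induction on $t$. For composition, tensor and trace, use (T), (S) and (V) to move traces outwards and merge them. For $\later$, use (L), the fact that $\later$ is symmetric monoidal, and $\later p=p\later$. For $p$, use the fact that it is monoidal.

In the diagram of $g$, join each output in $Z$ to the corresponding input in $\later Z$ through a delay. Every closed path passes through one of these delays, since $g$ is acyclic. No closed path consists of delays only, because each delay increases the exponent of $\later$. So the diagram of $t$ has no bare loops, and we have obtained a timing $\ell$ of it. The added delays form a cut, which shows that $t=[\ell]$.

\paragraph{Lowering one box.}
Suppose that $\ell(v)>0$ and that every wire entering $v$ has positive slack. Lowering $\ell(v)$ by one gives another timing $\ell^-$. We claim that $[\ell]=[\ell^-]$.

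Write the box $v$ as $\later h$, with $h:X'\to X$, and use the cut consisting of all delays. All inputs of $v$ then become external. Hence, for a suitable acyclic $g$,
\[
[\ell]=\Tr^{X'\otimes Z}\bigl(g\cdot(\later(h\otimes Z)\otimes A)\bigr)
\overset{\text{(Sl)}}{=}\Tr^{X\otimes Z}\bigl((h\otimes Z\otimes B)\cdot g\bigr)=[\ell^-].
\]

\paragraph{Comparing two timings.}
Let $s$ and $t$ have isomorphic diagrams. Then $s=[\ell]$ and $t=[\ell']$ for two timings of one diagram. The condition on each slack is a lower bound on a difference of two levels. Such bounds are preserved by pointwise minima, so $\ell''=\min(\ell,\ell')$ is a timing. By symmetry, it suffices to prove $[\ell]=[\ell'']$.

Let $V$ be the set of boxes with $\ell(v)>\ell''(v)$, and suppose that it is nonempty. Note that $\star\notin V$. If a wire entering $V$ has slack zero under $\ell$, then its source also lies in $V$, since otherwise its slack under $\ell''$ would be negative. If every box of $V$ had such an incoming wire, following these wires backwards would produce a cycle of total slack zero, which is impossible.

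So some box of $V$ can be lowered. The result is a timing that is still at least $\ell''$ and has the same term. Induction on $\sum_v(\ell(v)-\ell''(v))$ gives $[\ell]=[\ell'']$. \qed

\end{document}
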